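\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Int}{int}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{Low-energy states of Toeplitz operators on a lattice:\\ order by disorder in infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
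\maketitle

\begin{abstract}
In the semiclassical limit, the ground state of a Toeplitz operator with finitely many degrees of freedom selects the classical minima of least zero-point energy. We prove that, on an infinite lattice of dimension $d\geq2$, this selection causes spontaneous symmetry breaking at a small but fixed value of the Planck constant. The result covers analytic finite-range interactions with stiff periodic classical ground states, and holds at zero and low temperature. It needs neither reflection positivity nor a spectral gap, and allows continuous symmetries. In particular, the large-spin $J_1$--$J_2$ Heisenberg antiferromagnets on the triangular and face-centred cubic lattices break the lattice rotations, as spin-wave theory predicts.
\end{abstract}
\tableofcontents

\section{Introduction}
\subsection{Motivations}

The classical ground states of a frustrated magnet often form a family larger than its symmetries would explain. Quantum fluctuations assign a zero-point energy to each member of the family. The principle of \emph{quantum order by disorder}, due to Shender \cite{She} after a thermal analogue by Villain et al.\ \cite{Vil}, says that the infinite system orders in one of the configurations where this energy is least; see also \cite{Hen,CCL,DS}.

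For finitely many degrees of freedom, the selection is well understood. Helffer and Sj\"ostrand \cite{HS} treated Schr\"odinger operators. Deleporte treated Toeplitz operators, hence spin systems, for non-degenerate wells \cite{Del1} and then for general minimal sets \cite{Del2}. In these results the spin tends to infinity on a fixed graph. The physical principle concerns the opposite order of limits, and it asserts more than localization: one of several equivalent minima should prevail through the whole sample.

Rigorous phase transitions of a related kind have been obtained in two ways. Reflection positivity yields thermal order by disorder in classical models \cite{BCK}. Biskup, Chayes and Starr \cite{BCS} carried such results over to reflection positive quantum models of spin $S$, for $\beta\ll\sqrt S$ in units where the classical energy is of order one. The selection is still thermal in that range, since zero-point energy only dominates for $\beta\gg S$. Quantum Pirogov--Sinai theory \cite{BKU,DFF,KU} reaches zero temperature and captures interactions generated by fluctuations, but for perturbations of classical models with discrete spins. Yin and Lucas \cite{YL} allow gapless systems, in which the order is already present classically. None of these methods applies to continuous spins whose domain walls owe their tension to zero-point motion.

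We prove the principle in this situation (Theorem A). We then check its hypotheses for a class of Heisenberg models (Theorem B).

\subsection{K\"ahler quantization on a lattice}

Let $M_0$ be a compact connected K\"ahler manifold with a prequantum bundle, and let $M=M_0^\nu$ describe a unit cell with $\nu$ spins. We write $H_N(M)$ for the space of holomorphic sections of the $N$-th power of the bundle. The Toeplitz operator $T_N(f)$ is the compression to this space of the multiplication by $f$. The quantization of a product is the tensor product of the quantizations. For $M_0=\mathbb S^2$ one obtains the spin $S=N/2$, and the coordinates are quantized as $\mathbf S/(S+1)$. We fix a real-analytic embedding of $M$ in a Euclidean space, in which distances are measured.

Let $d\geq2$, and let $h$ be a real function on $M^{\{0,1\}^d}$. A configuration $\sigma:\Z^d\to M$ gives the cell $x+[0,1]^d$ the energy $h_x(\sigma)=h((\sigma_{x+y})_{y\in\{0,1\}^d})$. We write $H_A$ for the sum of these energies over the cells contained in $A\subset\R^d$. The quantum system has the interaction $(T_N(h_x))_{x\in\Z^d}$.

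\begin{defn}
The function $h$ is \emph{stiff} if it is real-analytic, $\min h=0$, and $h(\sigma)\geq c\sum_{x,y\in\{0,1\}^d}|\sigma_x-\sigma_y|^2$ for some $c>0$.
\end{defn}

The configurations of zero energy are then the constants in
$$Z=\{\bar h=0\}\subset M,\qquad \bar h(p)=h(p,\dots,p).$$
The set $Z$ may be singular, and $\bar h$ may vanish on it to any order.

\begin{rem}\label{rem:block}
Periodic ground states become constant once the unit cell is enlarged. Longer ranges are covered too. Suppose that $h\geq0$ is analytic, has finite range, vanishes at some constant configuration, and dominates $c\sum_i|\sigma_0-\sigma_{e_i}|^2$. Group the sites into large blocks, and share a small multiple of each $|\sigma_x-\sigma_{x+e_i}|^2$ between all the block terms whose support contains this edge. The result is stiff, and the total energy is unchanged.
\end{rem}

An \emph{equilibrium state} at inverse temperature $\beta\in(0,+\infty]$ is a translation-invariant state of the infinite system which minimizes the free energy per site. Equivalently, it is a translation-invariant KMS state, or ground state if $\beta=+\infty$ \cite[Section 6.2]{BR}.

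\subsection{Main results}

For a nonnegative quadratic form $G$ on $\C^m$, let $\mu(G)$ be the bottom of the spectrum of its Toeplitz operator on the Bargmann space with weight $e^{-|v|^2}$. Given $z\in Z$, choose a holomorphic chart centred at $z$ in which the local weight $e^{-\varphi}$ of the bundle satisfies $\partial\bar\partial\varphi(z)=\mathrm{Id}$. Let $G_{z,\ell}$ be the quadratic part at $z$ of $H_{[0,\ell]^d}$, as a function of the interior sites. The \emph{zero-point energy} is
$$\mu(z)=\lim_{\ell\to\infty}\ell^{-d}\mu(G_{z,\ell}).$$
This is the quantity computed by linear spin-wave theory. It exists and is continuous (Lemma \ref{lem:mu}). Let $\mu_*$ be its minimum, and $Z_*=\{z\in Z:\mu(z)=\mu_*\}$.

A \emph{symmetry} is a map of the form $(g\sigma)_{Ax+t_a,\pi(a)}=g_a(\sigma_{x,a})$ which preserves $Z$, and preserves the total energy of the configurations that differ from a point of $Z$ at finitely many sites. Here $A\in GL_d(\Z)$, $t_a\in\Z^d$, and $\pi$ permutes $\{1,\dots,\nu\}$. The $g_a$ are isometries of $M_0$ which lift to the bundle, and are all holomorphic or all antiholomorphic. Thus $g$ acts unitarily or antiunitarily on the quantum system.

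\begin{defn}
A stiff function satisfies the \emph{selection condition} when:
\begin{itemize}
\item $Z_*$ is a disjoint union of closed connected submanifolds $Z_1,\dots,Z_r$, which may be points;
\item there are points $p_j\in Z_j$ which are images of one another by symmetries;
\item $\mu(z)-\mu_*\geq c\dist(z,Z_*)^m$ on $Z$, for some $c,m>0$.
\end{itemize}
\end{defn}

\begin{theorem}
Let $d\geq2$ and let $h$ satisfy the selection condition. There exists $s>0$ such that, for every $\epsilon>0$, for all $N$ large enough and all $\beta\in[N(\log N)^s,+\infty]$, the following holds.
\begin{enumerate}
\item Every equilibrium state $\omega$ satisfies $\omega\big(T_N(\dist(\sigma_0,Z_*))\big)\leq\epsilon$.
\item For each $j$ there is an equilibrium state $\omega_j$ with $\omega_j\big(T_N(\dist(\sigma_0,Z_j))\big)\leq\epsilon$.
\end{enumerate}
In particular, $r$ distinct phases coexist.
\end{theorem}

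We apply this to the Heisenberg Hamiltonian $\sum_{x,y}J(x-y)\,\mathbf S_x\cdot\mathbf S_y$ on a Bravais lattice, identified with $\Z^d$. We suppose that $J$ is real and even, that $J(0)=0$, and that the support of $J$ is finite and generates $\Z^d$.

\begin{theorem}
Let $d\geq 2$. Suppose that the Fourier transform $\hat J$ is minimal exactly at points $k_1,\dots,k_r\in\{0,\pi\}^d$, with $r\geq2$, and that these minima are non-degenerate and permuted transitively by $\{A\in GL_d(\Z):J\circ A=J\}$. If $r\geq4$, suppose also that their Hessians are pairwise non-proportional.

There exists $s>0$ such that, for every $\epsilon>0$, for all spins $S$ large enough and all temperatures in $[0,S(\log S)^{-s}]$, there are equilibrium states $\omega_1,\dots,\omega_r$ with
$$\big|S^{-2}\omega_j(\mathbf S_x\cdot\mathbf S_y)-e^{ik_j\cdot(x-y)}\big|\leq\epsilon\qquad\text{whenever }J(x-y)\neq0.$$
The point group is therefore spontaneously broken.
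\end{theorem}

With couplings $J_1>0$ and $J_2$ between first and second neighbours, this gives:
\begin{itemize}
\item three stripe phases on the triangular lattice for $1/8<J_2/J_1<1$, as predicted in \cite{JDGB,CJ};
\item three phases on the face-centred cubic lattice for $J_2<0$, and four for $J_2>J_1/2$; see \cite{YHS} for the spin-wave analysis of the latter case.
\end{itemize}
Every mirror of these lattices contains sites, so the usual quantum reflection positivity is not available for them.

We do not claim that the continuous symmetry within a component $Z_j$ is broken. Models with non-periodic classical ground states, such as the nearest-neighbour kagome antiferromagnet, are not stiff and are not covered.

\subsection{Methods -- contours without cluster expansions}

If the spins on the boundary of a small cube are frozen, stiffness turns its interior into a non-degenerate well in the sense of \cite{Del1}. A version of the well asymptotics with control on the dimension then compares the quantum energy with a classical energy of Ginzburg--Landau type. In this energy a domain wall has a tension at least of order $N^{-1/2}$. Cutting the system inside one phase costs much less.

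We reveal a contour by successive measurements, and remove it by surgery. As in Pirogov--Sinai theory \cite{PS}, this requires a comparison of the free energies of two phases in the same region. Symmetry does not provide it, because a lattice rotation moves the region. No cluster expansion is available either, since the phases may be gapless. Instead we use an induction on the volume. The comparison in small regions yields a Peierls inequality in a larger cube. An Agmon-type estimate then shows that this cube is ordered. The free energy is therefore almost additive there, and hence proportional to the volume up to a small surface term. This extends the comparison.

Several ingredients are adapted from elsewhere. Coarse-grained contours are used for Kac potentials in \cite{LMP}. The wall estimate is that of Modica and Mortola \cite{MM}. Averaged retractions onto a skeleton come from \cite{FF,HL}, and Lemma \ref{lem:local} is the hole-filling argument of elliptic regularity. Energy barriers are converted into contour estimates, by other means, in \cite{FL,YL}.

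\subsection{Outline}

Section 2 treats wells in large dimension. Section 3 introduces the classical effective energy. Section 4 contains the Peierls inequality. Theorem A is proved in Section 5, and Theorem B in Section 6. Throughout, $N$ is large. The threshold on $N$ and the constants $c,C>0$ never depend on $\beta$ or on the volume, and $c,C$ do not depend on $N$.

\section{Toeplitz operators with many sites}
\subsection{Husimi measures}

A state $\rho$ on a finite set $D$ of sites has a Husimi measure, which is the probability on $M^D$ given by $\E f=\tr(\rho\,T_N(f))$. It is the law of the outcome when each site is measured against coherent states. To \emph{reveal} $D'\subset D$ is to condition on $\sigma|_{D'}$. We use three standard facts, in which $\Ent$ is the von Neumann entropy.

\begin{itemize}
\item[(H1)] After $D'$ is revealed, the law of the other sites is the Husimi measure of a state $\rho'$ on $D\setminus D'$.
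\item[(H2)] For $D''\subset D\setminus D'$, one has $\Ent(\rho|_{D''})\leq\E\Ent(\rho'|_{D''})+C|D'|\log N$. Indeed a measurement does not increase mutual information, and $\dim H_N(M)\leq N^C$. By subadditivity, $\Ent(\rho)\leq\E\Ent(\rho')+C|D'|\log N$.
\item[(H3)] In the coherent state at $p$, one has $\E f=f(p)+O(N^{-1})$, uniformly in $p$ and for $f$ in a bounded subset of $C^\infty(M)$ \cite{Cha}. Hence replacing a spin frozen at $p$ by this state changes the energy by $O(N^{-1})$.
\end{itemize}

\subsection{Quadratic symbols}

Let $G\geq0$ be a quadratic form on $\C^m=\R^{2m}$, and let $\mathcal J$ be the symplectic matrix. The comparison with Weyl quantization (see \cite[Section 2]{Del2}) gives
\begin{equation}\label{eq:mu}
\mu(G)=\tfrac14\tr G+\tfrac14\|X\mathcal JX^T\|_1\qquad\text{whenever }G=X^TX,
\end{equation}
where $\|\cdot\|_1$ is the trace norm. If $G>0$, Williamson's normal form \cite{Wil} provides a complex symmetric matrix $B$, with $\|B\|<1$, and vectors $a_k$, such that
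\begin{equation}\label{eq:will}
G=\sum_k|l_k|^2,\qquad l_k(v)=a_k\cdot(\bar v-Bv),\qquad\mu(G)=\sum_k|a_k|^2.
\end{equation}
The ground state is then $e^{v\cdot Bv/2}$.

\begin{lem}\label{lem:mu}
The limit $\mu(z)$ exists, it is $\frac12$-H\"older on $Z$, and $|\mu(G_{z,\ell})-\ell^d\mu(z)|\leq C\ell^{d-1}$.
\end{lem}
\begin{proof}
Consider nonnegative forms of bounded norm. Adding a nonnegative form of rank $k$ appends $k$ rows to $X$ in \eqref{eq:mu}, and changes $\mu$ by $O(k)$. Since $G+(G'-G)_+=G'+(G-G')_+$, it follows that
\begin{equation}\label{eq:rank}
|\mu(G)-\mu(G')|\leq C\operatorname{rank}(G-G').
\end{equation}
The form $G_{z,k\ell}$ differs from a direct sum of $k^d$ copies of $G_{z,\ell}$ by a form of rank $O(k^d\ell^{d-1})$. Comparing the sides $k$ and $\ell$ with $k\ell$ gives the limit and the rate. Finally, $\|G^{1/2}-G'^{1/2}\|\leq\|G-G'\|^{1/2}$. In charts depending smoothly on their centre, one has $\|G_{z,\ell}-G_{z',\ell}\|\leq C|z-z'|$, so \eqref{eq:mu} gives the H\"older bound.
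\end{proof}

We extend $\mu-\mu_*$ to $M$ by
$$V(p)=\min_{z\in Z}\big(\mu(z)-\mu_*+C|p-z|^{1/2}\big),$$
with $C$ large. The function $V$ is nonnegative and $\frac12$-H\"older, and it vanishes exactly on $Z_*$.

Analyticity enters through the following two facts, valid for some $\alpha>0$.
\begin{itemize}
\item[(A1)] If $\bar h(p)$ is small, the descending gradient line of $\bar h$ from $p$ converges to a point of $Z$, and has length at most $C\bar h(p)^\alpha$ \cite{Loj}.
\item[(A2)] Two close points $z,z'\in Z$ are joined in $Z$ by a path of length at most $C|z-z'|^\alpha$ \cite[Theorem 6.10]{BM}.
\end{itemize}

\subsection{A well in large dimension}

Let $q=[0,\ell]^d$, and freeze the sites of $\partial q$ at values $w$. Let $g(w)$ be the minimum of $H_q$ over the interior sites, and let $\lambda(w)$ be the first eigenvalue of the corresponding Toeplitz operator.

\begin{prop}\label{prop:well}
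If $\ell\geq2$ is at most a fixed power of $\log N$, then for every $w$,
$$\big|\lambda(w)-g(w)-N^{-1}\ell^d(\mu_*+V(w_0))\big|\leq\tfrac12g(w)+CN^{-1}\ell^{d-1}.$$
\end{prop}
\begin{proof}
Positivity and (H3) give $g\leq\lambda\leq g+C\ell^d/N$. This settles the case $g\geq N^{-1/2}$, so assume $g<N^{-1/2}$. We call \emph{small} a quantity bounded by a negative power of $N$. Powers of $\ell$ do not affect smallness.

By stiffness, every configuration with boundary values $w$ satisfies $|\sigma_x-w_0|^2\leq C\ell H_q(\sigma)$. Since $\sqrt h$ is Lipschitz, we also have $\bar h(w_0)\leq Cg$. Let $\sigma^*$ be a minimizer. By (A1), all its values lie within $\delta^2$ of some $z\in Z$, where $\delta=N^{-\alpha'}$ and $\alpha'\in(0,\frac14)$ is fixed. In the chart at $z$, put $v=\sigma-\sigma^*$ and $G=G_{z,\ell}$. Stiffness and the Poincar\'e inequality give $G\geq c\ell^{-2}|v|^2$. Therefore
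$$H_q-g=(1+O(\delta\ell^2))\,G(v)\qquad\text{if }\max_x|v_x|\leq\delta,$$
while $H_q-g\geq c\delta^2/\ell$ outside the set $\{\max|v_x|\leq\delta/2\}$. By Lemma \ref{lem:mu} and the H\"older continuity of $V$, it suffices to prove that $N(\lambda-g)-\mu(G)$ is small.

\emph{Lower bound.} Since $\lambda-g\leq C\ell^d/N$, the ground state has small mass outside $\{\max|v_x|\leq\delta/2\}$. In a holomorphic frame its density is $|f|^2e^{-\Psi}$, where $f$ is holomorphic and $\partial\bar\partial\Psi\leq N(1+C\delta)$ on $\{\max|v_x|\leq\delta\}$. Let $u=\chi f$, where $\chi$ is a product of cutoffs between the radii $\delta/2$ and $\delta$. Let $D=a_k\cdot\partial$, so that $D\bar l_k=|a_k|^2$. With norms taken in $L^2(e^{-\Psi})$, integration by parts gives
\begin{align*}
|a_k|^2\|u\|^2&=-\int\bar l_k\,D(|u|^2e^{-\Psi})\leq\|l_ku\|\big(\|(D-D\Psi)u\|+\|\bar Du\|\big),\\
\|(D-D\Psi)u\|^2&=\|\bar Du\|^2+\int(D\bar D\Psi)|u|^2e^{-\Psi}.
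\end{align*}
Moreover $\|\bar Du\|\leq C|a_k|\ell^{d/2}/\delta$. Hence $N\|l_ku\|^2\geq|a_k|^2$ up to a small relative error. We sum over $k$ and use \eqref{eq:will}.

\emph{Upper bound.} At each site, make a linear change of coordinates $1+O(\delta)$ and choose a frame so that $\varphi=|v_x|^2+O(|v_x|^3)$. This changes $G$ by a small relative error. Let $u$ be $e^{Nv\cdot Bv/2}$, cut off at $|v_x|\sim N^{-2/5}$. Where the cutoff equals $1$, the density of $u$ is proportional, up to a small relative error, to a Gaussian under which $G$ has mean $\mu(G)/N$. Under this Gaussian, $|v|^2$ has mean at most $C\ell^{d+2}/N$. Hence the cutoff has an effect $O(N^{-\infty})$, and $\|\bar\partial u\|=O(N^{-\infty})\|u\|$. By H\"ormander's $L^2$ estimate, applied in each factor $M$, the section $u$ is within $O(N^{-\infty})\|u\|$ of a holomorphic one. This is the required test function.
\end{proof}

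\section{The effective energy}
\subsection{Potential and scales}

For $p$ in the ambient Euclidean space, let
$$U(p)=\min_{p'\in M}\big(|p-p'|^2+\bar h(p')+N^{-1}V(p')\big).$$
Then $\sqrt U$ is $1$-Lipschitz, $U=0$ on $Z_*$, and $U\geq c/N$ outside any fixed neighbourhood of $Z_*$. Since $\sqrt{\bar h}$ is Lipschitz and $V$ is $\frac12$-H\"older, Young's inequality gives
\begin{equation}\label{eq:U}
U\leq\bar h+N^{-1}V\leq CU+CN^{-4/3}\qquad\text{on }M.
\end{equation}

\begin{lem}\label{lem:path}
There are $a\in(0,1]$ and disjoint neighbourhoods $O_j$ of the $Z_j$, independent of $N$, with the following property. Each $p\in O_j$ is joined to $Z_j$ by a path of length at most $C\min(1,(NU(p))^a)$, along which $U\leq U(p)+C/N$.
\end{lem}
\begin{proof}
Note that $U(p)\leq\dist(p,Z_j)^2$. Go straight from $p$ to the minimizer $p'$, then follow the gradient line of (A1) to a point $z\in Z$. The length so far is at most $CU(p)^{\alpha}$, if we take $\alpha\leq\frac12$. Hence $z$ is close to $Z_j$, and $V(z)\leq NU(p)+CU(p)^{\alpha/2}$. The selection condition gives $\dist(z,Z_j)\leq CV(z)^{1/m}$. We finish with (A2).
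\end{proof}

We now fix the scales:
\begin{gather*}
\Lambda=\log N,\qquad K=\Lambda^{(3d+7)/a},\qquad\ell=\lceil K^2\rceil,\qquad R=\ell\lceil K\sqrt N/\ell\rceil,\\
\tau=R^{d-1}N^{-1/2},\qquad\kappa=K^{-a}\tau=\Lambda^{-3d-7}\tau.
\end{gather*}
We assume $NK^2\Lambda\leq\beta<+\infty$, which defines the exponent $s$ in Theorem A. The number $\tau$ is the cost of a wall across a cube of side $R$. The number $\kappa$ bounds the errors made in such a cube:
\begin{equation}\label{eq:errors}
R^{d-2}+\frac{R^d}{N\ell}+\frac{\ell R^{d-1}}N+\frac{R^d\Lambda}\beta\leq C\kappa.
\end{equation}

\emph{Tiles} and \emph{boxes} are the closed cubes of the grids $\ell\Z^d$ and $R\Z^d$, respectively. A \emph{region} $A$ is a set of boxes, identified with their union. We write $\#A$ for its number of boxes and $|\partial A|$ for the number of box faces in its boundary. A region is \emph{connected} if it is connected through faces.

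\subsection{Comparison with the quantum energy}

We extend a configuration $\xi$ multi-affinely to each cell, and set
$$\cE_A(\xi)=\int_A|\nabla\xi|^2+U(\xi),\qquad W_A=H_A-N^{-1}\mu_*\operatorname{vol}(A).$$
Given $\sigma$, let $\sigma^*$ be equal to $\sigma$ on the boundary of each tile $q$, and minimize $H_q$ inside it. We choose the minimizer as a Borel function of the boundary values.

\begin{prop}\label{prop:eff}
\begin{enumerate}
\item Let $b$ be a box, some of whose boundary sites may be frozen. In any state, $\E W_b\geq c\,\E\,\cE_b(\sigma^*)-C\kappa$.
\item For any configuration $\xi$ on a finite region $A$, there is a state on the interior sites of $A$ such that, with boundary values $\xi$, one has $\E W_A\leq C\cE_A(\xi)+C\kappa\#A$.
\end{enumerate}
\end{prop}
\begin{proof}
By stiffness, and because $\sqrt h$ is Lipschitz, $h_x(\xi)$ is comparable with $\bar h(\xi_x)$ plus the squared oscillation of $\xi$ on the cell. On a tile $q$ with corner $x$, the function $V(\xi)$ oscillates by at most $C(\ell H_q)^{1/4}$. By \eqref{eq:U} and Young's inequality, $H_q(\xi)+N^{-1}\ell^dV(\xi_x)$ and $\cE_q(\xi)$ are thus comparable, up to an additive error $C\ell^{d-1}/N$.

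For the first claim, reveal the boundaries of the tiles, then use (H1) and Proposition \ref{prop:well}. For the second, put in each tile the ground state with boundary values $\xi$, and put coherent states on the boundaries of the tiles. Then use Proposition \ref{prop:well} and (H3). In both cases the error per box is $O(R^d/(N\ell))$.
\end{proof}

\subsection{Phases and walls}

Fix smooth functions $0\leq f_j\leq1$, supported in $O_j$ and equal to $1$ near $Z_j$. Let $m_j(A)$ be the mean of $f_j(\xi)$ over $A$. The cost of reaching $p_j$ is measured by
$$\Theta_j(p)=\min_{\gamma(0)=p,\ \gamma(R)=p_j}\int_0^R|\gamma'|^2+U(\gamma),\qquad\theta_{j,b}=\frac1R\int_b\Theta_j(\xi).$$
Moving to $p_j$ in unit time shows that $\theta_{j,b}\leq CR^{d-1}$ always holds.

\begin{lem}\label{lem:wall}
\begin{enumerate}
\item If $A$ is a box, or a pair of boxes sharing a face, then
$$m_j(A)(1-m_j(A))+\Big(1-\sum_im_i(A)\Big)\leq C\cE_A(\xi)/\tau.$$
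\item If $m_j(b)\geq\frac18$, then $\theta_{j,b}\leq C(\cE_b(\xi)+\kappa)$.
\end{enumerate}
\end{lem}
\begin{proof}
The functions $|\nabla f_j|^2$, $f_j(1-f_j)$ and $1-\sum f_i$ are bounded by $CNU$. In particular $|\nabla(f_j(\xi))|\leq C\sqrt N(|\nabla\xi|^2+U(\xi))$. By the $L^1$ Poincar\'e inequality, the variance of $f_j(\xi)$ on $A$ is at most $C\cE_A/\tau$. Adding the mean of $f_j(1-f_j)$ to this variance gives $m_j(1-m_j)$. Since $N/R^d\leq1/\tau$, the first claim follows.

Let $p\in O_j$ and $t=\min(1,(NU(p))^a)$. Run through the path of Lemma \ref{lem:path} in time $t\sqrt N$, then move inside $Z_j$ to $p_j$ in the remaining time. The cost is at most $CtN^{-1/2}(1+NU(p))+C/R$. Distinguishing whether $NU(p)\leq1/K$ or not, we find
$$\Theta_j(p)\leq CRU(p)+CK^{-a}N^{-1/2}.$$
For almost all $x,y\in b$, concatenation of paths gives
$$\Theta_j(\xi(x))\leq CR\int_0^1\big(|\nabla\xi|^2+U(\xi)\big)((1-t)x+ty)\,dt+2\Theta_j(\xi(y)).$$
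Average over $x\in b$ and over $y\in b\cap\xi^{-1}(O_j)$, a set of volume at least $R^d/8$. The point $(1-t)x+ty$ has density at most $CR^{-d}$, and the second claim follows.
\end{proof}

Fix a small $c_0>0$. A box is \emph{good} if $\cE_b\leq c_0\tau$, and \emph{bad} otherwise. By the lemma, a good box has a unique \emph{label} $j$ with $m_j(b)\geq0.9$. Two good boxes sharing a face have the same label.

\subsection{Interpolation}

Let $\Omega$ be a region with bounded boundary. We write $\Omega^+$ for its $20R$-neighbourhood in the sup norm. The \emph{layer} of $\Omega$ is the region $\cL=\Omega^+\setminus\Omega$.

We need to bring a configuration to a constant across the layer. A linear interpolation would leave $Z$ and cost too much, and the topology of $Z_j$ may force vortices. We therefore deform the domain. The factor $\Lambda$ below pays for the vortices.

\begin{prop}\label{prop:interp}
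For every configuration $\xi$ on $\cL$ and every $j$, there is a configuration $\xi'$ on $\cL$, equal to $\xi$ on $\partial\Omega$ and to $p_j$ on $\partial\Omega^+$, such that
$$\cE_\cL(\xi')\leq C\Lambda\sum_{b\in\cL}\big(\cE_b(\xi)+\theta_{j,b}+\kappa\big).$$
If $Q$ is a cube of $n^d$ boxes with $n\geq16$, and $\xi=p_j$ outside $\Int Q$, then one can require the same of $\xi'$.
\end{prop}
\begin{proof}
We take $R$ as the unit of length. The energy becomes $R^{d-2}\int e$, with density $e=|\nabla\xi|^2+R^2U(\xi)$, and $\theta_{j,b}=R^{d-2}\int_bR\,\Theta_j(\xi)$.

\emph{A retraction.} For $y\in\R^{d+1}$, let $v_i=y_i-\lfloor y_i\rfloor-\frac12$. Let $\varrho(y)$ be the maximum of $1/R$ and the second smallest of the $|v_i|$. Define
$$P(y)_i=y_i-v_i+\frac{v_i}{2\max(|v_i|,\varrho)}.$$
The map $P$ is continuous and preserves each face of the unit grid, and $|\nabla P|\leq C/\varrho$. If $\varrho>1/R$, then $P(y)$ lies on an edge of the grid. From now on $y\in\R^d$ and $t\in[0,1]$, and we write $P(y,t)=(y+\Delta(y,t),P_0(y,t))$. Here $\Delta$ is periodic in $y$ and $|\Delta|_\infty\leq\frac12$. The integrals of $\varrho^{-2}$ over $[0,1]^{d+1}$ and over its faces $t=0$ and $t=1$ are $O(\Lambda)$.

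\emph{A homotopy.} Choose $(s,s')$ uniformly at random in $[0,1]^d\times[0,1]$. For each point $o$ of the grid $s+\Z^d$ in $\cL$, let $\gamma_o$ be an optimal path from $\xi(o)$ to $p_j$, parametrized by $[0,1]$. We can take it in the convex hull of $M$. Its energy density $e_o$ has integral $R\,\Theta_j(\xi(o))$. With $(\phi_o)$ the multi-affine partition of unity of this grid, set
$$\Xi(x,t)=(1-t)\xi(x)+tp_j+\sum_o\phi_o(x)\big(\gamma_o(t)-(1-t)\xi(o)-tp_j\big).$$
Then $\Xi(\cdot,0)=\xi$, $\Xi(\cdot,1)=p_j$, and $\Xi(o,\cdot)=\gamma_o$.

\emph{The interpolating field.} If $Q$ is given, let $u(x)=\frac4n(\pi_Q(x)-x_Q)$, where $\pi_Q$ is the nearest-point projection on $Q$ and $x_Q$ is the centre of $Q$. Otherwise let $u=0$. Let $\delta(x)$ be the sup-norm distance to $\Omega$. Let $t_1$ and $t_2$ be the truncations to $[0,1]$ of $(\delta-1)/12$ and $\delta-13-s'$. With $y=x+u(x)-s$, define
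$$\hat x=x+t_1\big(u(x)+\Delta(y,t_2)\big),\qquad\eta(x)=\Xi\big(\hat x,P_0(y,t_2)\big).$$
Thus $\eta=\xi$ for $\delta\leq1$, $\eta(x)=\xi(\hat x)$ for $\delta\leq13$, and $\eta=p_j$ for $\delta\geq15$. Since $|u|_\infty\leq2$, only values of $\xi$ in $\cL$ are used. If $x\notin\Int Q$, one component of $u(x)$ points outwards and has size $2$. Then $\hat x\notin\Int Q$, and if $t_1=1$ the whole grid cell containing $\hat x$ is outside $\Int Q$. Hence $\eta(x)=p_j$.

For almost every $(s,s',x)$, the energy density of $\eta$ at $x$ is at most
\begin{equation}\label{eq:density}
C\varrho(y,t_2)^{-2}\Big(1+e(\hat x)+1_{0<P_0<1}\sum_oe_o(P_0)\Big),
\end{equation}
where $o$ runs over the vertices of the grid cell containing $x+u(x)$. For the gradient term this is the chain rule. For the potential term, either $\varrho=1/R$ and $R^2U(\eta)\leq C\varrho^{-2}$, or $P$ lies on an edge and $\eta(x)$ is one of $\xi(\hat x)$, $p_j$, $\gamma_o(P_0)$.

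We average \eqref{eq:density} over $(s,s')$ and integrate over $\{0<\delta\leq15\}$. For fixed $x$, the variable $y$ is uniform modulo $\Z^d$. The variable $t_2$ is independent of $y$, and its law is at most the Lebesgue measure plus unit masses at $0$ and $1$. For a fixed vector $\Delta$, the map $x\mapsto t_1(u+\Delta)$ is $\frac12$-Lipschitz, so $x\mapsto\hat x$ is bi-Lipschitz. The first two terms of \eqref{eq:density} thus contribute at most $C\Lambda\int_\cL(1+e)$.

Where $0<P_0<1$, one has $\varrho=\varrho'(y):=\max(1/R,\min_{i\leq d}|v_i|)$, and $P_0$ is affine in $t$ with slope $1/(2\varrho')$. The integral in $t$ of the last term is therefore at most $C\sum_oR\,\Theta_j(\xi(o))/\varrho'(y)$. Now $\int dy/\varrho'\leq C\Lambda$, and the vectors $o-x-u(x)$ depend only on $y$ modulo $\Z^d$. This term thus contributes at most $C\Lambda\int_\cL R\,\Theta_j(\xi)$. By \eqref{eq:errors}, $\eta$ satisfies the required bound for some $(s,s')$.

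\emph{Back to the lattice.} Keep $\xi'=\xi$ on $\partial\Omega$. For any other site $x$, let $\eta_x$ be the mean of $\eta$ on a lattice cell of $\cL$ with vertex $x$, chosen outside $Q$ if possible. Let $\xi'_x\in M$ be a minimizer in the definition of $U(\eta_x)$. Then $|\xi'_x-\eta_x|^2\leq U(\eta_x)$, and $\xi'_x=p_j$ if $\eta_x=p_j$. The Poincar\'e inequality on neighbouring cells and the Lipschitz bound on $\sqrt U$ give $\cE_\cL(\xi')\leq C\cE_\cL(\eta)$.
\end{proof}

\section{The Peierls inequality}
\subsection{Cutting and gluing}

Let $A$ be a finite region. Freeze its boundary at $p_j$, and let $F_j(A)$ be the minimum of the free energy
$$\cF(\rho)=\E W_A-\beta^{-1}\Ent(\rho)$$
over the states on its interior sites. The minimum is reached at the Gibbs state. By Proposition \ref{prop:eff}, (H3) and \eqref{eq:errors}, if $A$ and $B$ have no common box, then
\begin{equation}\label{eq:sub}
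|F_j(A)|\leq C\kappa\#A,\qquad F_j(A\cup B)\leq F_j(A)+F_j(B)+C\kappa|\partial A|.
\end{equation}

In this section and the next, $Q$ is a cube of $n^d$ boxes with $n\geq16$, all sites outside $\Int Q$ are frozen at $p_j$, and $\rho$ is a state on the other sites. We put $e_b=\cE_b(\sigma^*)$ and $e(A)=\sum_{b\in A}e_b$. Goodness, labels, $m_i$ and $\theta_{i,b}$ all refer to $\sigma^*$. A box outside $Q$ has $e_b=0$ and label $j$.

Suppose that the layer $\cL$ of a region $\Omega$ has been revealed, and no interior site of $\Omega$. Let $\Phi(\Omega)$ be the conditional expectation of $W_{\Omega\cap Q}$, minus $\beta^{-1}$ times the entropy of the conditional state on the interior sites of $\Omega\cap Q$. Let
$$I_i(\cL)=\Lambda\sum_{b\in\cL}(e_b+\theta_{i,b}+\kappa).$$

\begin{lem}\label{lem:cut}
\begin{enumerate}
\item Reveal a bounded number of boxes one at a time, each decision depending only on earlier outcomes. If $\Gamma$ is the revealed region, then
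$$\cF(\rho)\geq\E\big[\Phi(\Gamma^c)+c\,e(\Gamma)-C\kappa\#\Gamma\big].$$
\item If $i=j$ or $\Omega^+\subset\Int Q$, then $F_i(\Omega^+\cap Q)\leq\Phi(\Omega)+CI_i(\cL)$.
\item If $i=j$ or $\Omega\supset Q^c$, then $F_j(Q)\leq\Phi(\Omega)+CI_i(\cL)+F_i(Q\setminus\Omega^+)$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\Gamma'$ has been revealed and that $b$ is the next box. By (H1), (H2) and Proposition \ref{prop:eff}, $\Phi(\Gamma'^c)$ is at least the conditional expectation of $\Phi((\Gamma'\cup b)^c)+ce_b-C\kappa$. Summing over the steps gives the first claim.

For the others, keep the conditional state in $\Omega\cap Q$. Apply Proposition \ref{prop:interp} to $\sigma^*$ and $p_i$, and fill $\cL\cap Q$ with the state that Proposition \ref{prop:eff} associates with $\xi'$. For the third claim, also fill $Q\setminus\Omega^+$ with its Gibbs state with boundary value $p_i$. Put coherent states on the interfaces. In each case the hypothesis ensures that the boundary values are the required ones.
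\end{proof}

\subsection{Removing a contour}

Let $\kappa'=\Lambda^{d+3}\kappa$ and $\kappa''=\Lambda^{2d+3}\kappa'=\tau/\Lambda$. We will prove the following comparison by induction on $n$:
\begin{equation}\tag{$\mathrm C_n$}
F_i(A)\leq F_{i'}(A)+\kappa'|\partial A|\quad\text{for all $i,i'$ and all $A$ inside a cube of $n^d$ boxes.}
\end{equation}
For such regions $\#A\leq n|\partial A|$. So by \eqref{eq:sub}, $(\mathrm C_n)$ holds up to any fixed $n_0$ once $N$ is large. From now on we assume $(\mathrm C_{n-1})$, with $n$ larger than a suitable constant $n_0\geq16$.

\begin{prop}\label{prop:peierls}
For every state $\rho$ and every finite connected region $\gamma$,
$$\cF(\rho)-F_j(Q)\geq c\,\E\,e(\gamma)-\kappa''\#\gamma.$$
\end{prop}
\begin{proof}
\emph{Exploration.} To \emph{saturate} a revealed region is to reveal $b^+$ for every revealed bad box $b$, repeatedly, until nothing new appears. Let $\Gamma_0$ be the saturation of $\gamma$. Given $\Gamma_k$, let $\cL_k\subset\Gamma_k$ be the layer of its complement, and let $Y_k=e(\Gamma_k)+\kappa''\#\gamma$. We stop if $e(\cL_k)\leq\Lambda^{-2}Y_k$. Otherwise we let $\Gamma_{k+1}$ be the saturation of $\Gamma_k^+$.

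Since $e_b=0$ outside $Q$, the process stops at a bounded index $k_*$. We drop the index for the final objects. The region $\Gamma$ is connected, and all boxes of $\cL$ are good.

The layer $\cL_k$ has no box in $\Gamma_{k-1}$. Hence $Y_{k-1}\leq(1-\Lambda^{-2})Y_k$ for $1\leq k<k_*$. The number of boxes of $\Gamma_k$ that are bad or belong to $\gamma$ is at most $Y_k/\kappa''$. Each box of $\Gamma$ is, for some $k$, within $20(k_*-k+1)$ boxes of one of these. Therefore
\begin{equation}\label{eq:size}
\#\Gamma\leq C\sum_{m\geq0}(m+1)^d(1-\Lambda^{-2})^{m-1}\frac Y{\kappa''}\leq\frac{CY}{\Lambda\kappa'},\qquad e(\cL)\leq\frac Y{\Lambda^2}.
\end{equation}

\emph{Labels.} Let $\Omega=\Gamma^c$. The open sets $\Int\Gamma$ and $\Int\Omega^+$ cover $\R^d$, their intersection is $\Int\cL$, and the first is connected. Since $H_1(\R^d)=0$, the Mayer--Vietoris sequence shows that each component of $\Omega^+$ contains exactly one component of $\cL$. The label is constant on the latter, and we give it to the former. This splits $\Omega$ into regions $\Omega_i$ according to the label. The regions $\Omega_i^+$ have no common box, and the layer of $\Omega_i$ consists of good boxes with label $i$.

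Let $i_0$ be the label of the unbounded component. There are two cases.
\begin{itemize}
\item If $\Gamma\subset Q$, then $Q^c\subset\Omega_{i_0}$.
\item If $\Gamma\not\subset Q$, then each box of $\Omega^+\setminus Q$ is connected, within $\Omega^+\setminus Q$, to a box of $\cL\setminus Q$. Its component has label $j$, and in particular $i_0=j$.
\end{itemize}
In both cases $\Omega_i^+\subset Q$ for $i\neq i_0$. Moreover $\Omega_i^+$ does not touch $\partial Q$. Indeed, a box of $\Omega_i^+$ touching $\partial Q$ would belong to the layer and share a face with a box outside $Q$. It would lie in $\Omega_{i_0}^+$ in the first case, and have label $j$ in the second. Thus $(\mathrm C_{n-1})$ applies to $\Omega_i^+$.

\emph{Surgery.} By Lemma \ref{lem:wall}, the quantities $I_i$ for the layers of the $\Omega_i$ add up to at most $C\Lambda(e(\cL)+\kappa\#\Gamma)$. Write $\lesssim$ for an inequality up to an additive error $C\Lambda e(\cL)+C\kappa'\#\Gamma$. The third claim of Lemma \ref{lem:cut} and \eqref{eq:sub}, then $(\mathrm C_{n-1})$, then the second claim of that lemma give
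$$F_j(Q)\lesssim\Phi(\Omega_{i_0})+\sum_{i\neq i_0}F_{i_0}(\Omega_i^+)\lesssim\Phi(\Omega_{i_0})+\sum_{i\neq i_0}F_i(\Omega_i^+)\lesssim\sum_i\Phi(\Omega_i).$$
By subadditivity of entropy, the last sum is at most $\Phi(\Omega)$. By \eqref{eq:size}, the errors are at most $CY/\Lambda$. The first claim of Lemma \ref{lem:cut} now gives
$$\cF(\rho)-F_j(Q)\geq\E\big[c\,e(\Gamma)-CY/\Lambda\big]\geq\tfrac c2\,\E\,e(\Gamma)-\kappa''\#\gamma.\qedhere$$
\end{proof}

\section{Coexistence of phases}

We now close the induction and prove Theorem A. From here on, $\rho$ is the Gibbs state in $Q$ with boundary value $p_j$, and $\langle\cdot\rangle$ is the quantum expectation in $\rho$.

\subsection{An Agmon estimate}

Let $f=1-f_j$. Let $X_b$ be the mean of $f(\sigma_x)$ over the lowest corners $x$ of the $(R/\ell)^d$ tiles of $b$. At these sites $\sigma=\sigma^*$, and on a tile $q$ the squared oscillation of $\sigma^*$ is at most $C\ell\,\cE_q(\sigma^*)$. Hence
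\begin{equation}\label{eq:X}
|X_b-(1-m_j(b))|^2\leq C\ell^{d+1}R^{-d}e_b\leq N^{-2/3}e_b/\tau.
\end{equation}

\begin{prop}\label{prop:agmon}
For each box $b$, the event $X_b\geq\frac34$ has Husimi probability at most $4/N$.
\end{prop}
\begin{proof}
The operators $t_x=T_N(f(\sigma_x))$ commute, so $\rho$ gives them a joint spectral distribution, which we call $\mathbf P$. The operator $\hat X_b=T_N(X_b)$ is a mean of the $t_x$. Fix a set of $k$ box faces whose union is connected. Let $\gamma$ be the set of boxes meeting this union; it is connected and $\#\gamma\leq Ck$. Define
$$\mathcal Y=\sum\hat X_{bb'}(1-\hat X_{bb'}),\qquad\hat X_{bb'}=\tfrac12(\hat X_b+\hat X_{b'}),$$
where the sum runs over the $k$ faces $b\cap b'$. The square of $\hat X_{bb'}$ differs by $O((\ell/R)^d)$ from the quantization of the square of its symbol. Lemma \ref{lem:wall} and \eqref{eq:X} thus show that, in any state, the expectation of $\mathcal Y$ is at most $C\E\,e(\gamma)/\tau+CkN^{-1/3}$.

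For $0\leq A\leq\Lambda^2$, consider the tilted state
$$\rho_A=B\rho B/\langle B^2\rangle,\qquad B=e^{A\mathcal Y}.$$
It has the same spectrum as $\rho^{1/2}B^2\rho^{1/2}/\langle B^2\rangle$, which is at most $\|B\|^2\rho$. Let $\hat H=T_N(W_Q)$, so that $\log\rho=\beta(F_j(Q)-\hat H)$. Operator monotonicity of the logarithm gives
$$\cF(\rho_A)-F_j(Q)\leq\frac{\langle B\hat HB-\frac12(\hat HB^2+B^2\hat H)\rangle}{\langle B^2\rangle}+\frac{\log\|B\|^2}\beta.$$
The second term is at most $Ak/\beta$. The first is at most $\|\hat H-\frac12(B^{-1}\hat HB+B\hat HB^{-1})\|$, which we bound cell by cell.

If we set $t_x=0$ at the vertices of a cell, $\mathcal Y$ becomes an operator which commutes with $\mathcal Y$ and with the energy of this cell. The change has norm $O((\ell/R)^d)$, and it vanishes except for $O(k(R/\ell)^d)$ cells. The terms linear in $A$ cancel, so the norm above is $O(kA^2(\ell/R)^d)$. Altogether $\cF(\rho_A)-F_j(Q)\leq k$.

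Proposition \ref{prop:peierls}, applied to $\rho_A$, now yields
$$\tr(\rho_A\mathcal Y)\leq Ck(\kappa''/\tau+N^{-1/3})\leq k/16.$$
The left-hand side is half the derivative of $\log\langle e^{2A\mathcal Y}\rangle$ in $A$. Integrating up to $A=\Lambda^2$ and using Markov's inequality, we get
$$\mathbf P(\mathcal Y\geq3k/16)\leq e^{-\Lambda^2k/4}.$$

If $\hat X_b>\frac12$, consider the outer boundary of the component of $b$ among the boxes with this property. It is a connected union of $k$ faces surrounding $b$, for which $\mathcal Y\geq3k/16$. Since $d\geq2$, there are at most $C^k$ such sets of faces. Hence $\mathbf P(\hat X_b>\frac12)\leq N^{-2}$.

It remains to return to the Husimi measure. For $0\leq\lambda\leq1$, one has $T_N(e^{\lambda f})\leq1+\lambda T_N(f)+\lambda^2\leq e^{\lambda T_N(f)+\lambda^2}$. Taking tensor products with $\lambda=4\Lambda(\ell/R)^d$ gives
$$\E\,e^{4\Lambda X_b}\leq2\langle e^{4\Lambda\hat X_b}\rangle\leq4N^2.$$
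Markov's inequality concludes the proof.
\end{proof}

If $X_b<\frac34$ and $m_j(b)<\frac18$, then $e_b\geq R^{d-1}$ by \eqref{eq:X}. Together with Lemma \ref{lem:wall} and the bound $\theta_{j,b}\leq CR^{d-1}$, this shows that $\theta_{j,b}\leq C(e_b+\kappa)$ whenever $X_b<\frac34$. The proposition therefore implies
\begin{equation}\label{eq:theta}
\E\,\theta_{j,b}\leq C(\E\,e_b+\kappa).
\end{equation}
The constant $\kappa'$ does not appear in \eqref{eq:theta}. This is why the constants will not grow along the induction.

\subsection{Almost additivity}

\begin{lem}\label{lem:local}
For each box $b$, one has $\E\,e_b\leq C\Lambda^{d+1}\kappa$.
\end{lem}
\begin{proof}
Let $B_0=b$, $B_k=B_{k-1}^+$ and $y_k=\E\,e(B_k)$. Reveal $B_k$, and apply the first and third claims of Lemma \ref{lem:cut} with $\Omega=B_k^c$ and $i=j$. Since $\cF(\rho)=F_j(Q)$, we obtain from \eqref{eq:sub} and \eqref{eq:theta}
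$$y_k\leq C\Lambda(y_k-y_{k-1}+\kappa k^d),\qquad\text{that is,}\qquad y_{k-1}\leq\Big(1-\frac1{C\Lambda}\Big)y_k+\kappa k^d.$$
The sequence $(y_k)$ is bounded, so iteration gives the claim for $y_0$.
\end{proof}

\begin{prop}\label{prop:volume}
Let $\phi_j=n^{-d}F_j(Q)$ and $\kappa_1=\Lambda^{d+2}\kappa$. For every region $A\subset Q$,
$$|F_j(A)-\phi_j\#A|\leq C\kappa_1|\partial A|.$$
\end{prop}
\begin{proof}
Order the interior sites of $Q$, and let $s_x$ be the conditional entropy in $\rho$ of the site $x$, given the earlier sites. Then $|s_x|\leq C\Lambda$ and $\sum s_x=\Ent(\rho)$. Strong subadditivity gives $\Ent(\rho|_D)\geq\sum_{x\in D}s_x$ for any set $D$ of sites. Assign each site to one box containing it. For $b\in Q$ let
$$\varepsilon_b=\E W_b-\beta^{-1}\sum_{x\text{ assigned to }b}s_x,\qquad\varepsilon(A)=\sum_{b\in A}\varepsilon_b.$$
We have $\varepsilon(Q)=F_j(Q)$ and $\varepsilon_b\geq-C\kappa$.

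Let $A'$ be either $A$ or $A^c$, and let $\Omega=\{b:b^+\subset A'\}$. Then $\Omega^+\subset A'$ and $\#(A'\setminus\Omega)\leq C|\partial A|$. Reveal the layer $\cL$ of $\Omega$. By (H2),
$$\E\,\Phi(\Omega)\leq\varepsilon(\Omega\cap Q)+C\kappa|\partial A|\leq\varepsilon(A'\cap Q)+C\kappa|\partial A|.$$
By \eqref{eq:theta} and Lemma \ref{lem:local}, $\E I_j(\cL)\leq C\kappa_1|\partial A|$. The second claim of Lemma \ref{lem:cut} and \eqref{eq:sub} then give $F_j(A'\cap Q)\leq\varepsilon(A'\cap Q)+C\kappa_1|\partial A|$. Since $F_j(Q)\leq F_j(A)+F_j(Q\setminus A)+C\kappa|\partial A|$, the two choices of $A'$ yield
\begin{equation}\label{eq:add}
|F_j(A)-\varepsilon(A)|\leq C\kappa_1|\partial A|\qquad\text{for all }A\subset Q.
\end{equation}

For $v\in R\Z^d$, let $A_v=A\cap(Q+v)$. Each box of $A$ belongs to $n^d$ of these regions, and
$$\sum_v|\partial A_v|\leq n^d|\partial A|+2dn^{d-1}\#A\leq Cn^d|\partial A|.$$
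Both $A_v$ and $A_v-v$ lie in $Q$, and they have the same free energy. By \eqref{eq:add}, the two sums
$$\sum_v\varepsilon(A_v)=n^d\varepsilon(A),\qquad\sum_v\varepsilon(A_v-v)=\#A\cdot F_j(Q)$$
differ by at most $C\kappa_1n^d|\partial A|$. We divide by $n^d$ and use \eqref{eq:add} once more.
\end{proof}

\subsection{End of the proof}

We first close the induction. Proposition \ref{prop:volume} holds for every $j$. Let $g$ be a symmetry sending $p_j$ to $p_i$, and let $Q'$ be a cube of $\lfloor cn\rfloor^d$ boxes, with $c$ small. The image by $g$ of the interior spins of $Q'$ fills a parallelepiped of the same volume, up to a bounded distance from its boundary. Let $A$ be the set of boxes within distance $R$ of this parallelepiped. If $n_0$ is large enough, $A$ fits in a translate of $Q$. Moreover $\#A=\#Q'+O(n^{d-1})$ and $|\partial A|=O(n^{d-1})$.

We build a state on $A$. Transport by $g$ the Gibbs state of $Q'$. In each tile of $A$ which contains no transported spin, put the ground state with boundary value $p_i$. Put coherent states at $p_i$ on all the remaining spins. Proposition \ref{prop:well}, (H3) and \eqref{eq:errors} give
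$$F_i(A)\leq F_j(Q')+C\kappa n^{d-1}.$$
Since $|\phi_i|\leq C\kappa$, Proposition \ref{prop:volume} yields $\phi_i\leq\phi_j+C\kappa_1/n$. Any region $A\subset Q$ has $\#A\leq n|\partial A|$, so the same proposition gives
$$F_i(A)\leq F_j(A)+C\kappa_1|\partial A|.$$
As $C\kappa_1\leq\Lambda\kappa_1=\kappa'$, this is $(\mathrm C_n)$. All the estimates of this section therefore hold for every $n>n_0$.

We now prove Theorem A. Below, $o(1)$ refers to $N\to\infty$, uniformly in $n$ and $\beta$. By \eqref{eq:sub} and \eqref{eq:errors}, the Gibbs state has mean energy $O(1/N)$ per cell. By stiffness, the mean of $\E|\sigma_x-\sigma^*_x|$ over $Q$ is $o(1)$. By Lemma \ref{lem:local}, $\E\,e_b=o(\tau)$. The mean of $NU(\sigma^*)$ is thus $o(1)$, and so is the mean distance from $\sigma^*$ to $Z_*$. Each box is good with probability $1-o(1)$. By \eqref{eq:X} and Proposition \ref{prop:agmon}, its label is $j$ with probability $1-o(1)$. Lemma \ref{lem:wall} then gives $\E\,m_j(b)=1-o(1)$. Hence
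$$\frac1{\operatorname{vol}(Q)}\sum_{x\in Q}\E\dist(\sigma_x,Z_j)=o(1).$$
Fix $N$, average the Gibbs state over the translations by the points of $Q$, and let $n\to\infty$. The boundary terms of the Hamiltonian are of surface order, so every limit point is an equilibrium state \cite[Section 6.2]{BR}. This is the state $\omega_j$. Its limit points as $\beta\to\infty$ are ground states with the same bound.

Finally, let $\omega$ be any equilibrium state, with $\beta=+\infty$ allowed. By \eqref{eq:sub}, its free energy per site is at most $\mu_*/N+C\kappa R^{-d}$. Hence $\E W_b\leq C\kappa$, and $\E\,e_b\leq C\kappa$ by Proposition \ref{prop:eff}. As above, this gives $\E\dist(\sigma_0,Z_*)=o(1)$. \qed

\section{Heisenberg models}

We deduce Theorem B from Theorem A. Let $D=\hat J-\min\hat J$, which we also view as a convolution operator, and let $\chi_j(x)=e^{ik_j\cdot x}=\pm1$. Up to a constant, the classical energy is $\langle\sigma,D\sigma\rangle$.

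\subsection{Stiffness}

\begin{prop}
After a change of unit cell, this energy comes from a stiff function, and $Z$ consists of the configurations of unit vectors of the form $z_x=\sum_j\chi_j(x)v_j$, with $v_j\in\R^3$.
\end{prop}
\begin{proof}
Choose an even real trigonometric polynomial $u$ equal to $\sqrt D$ on $\{0,\pi\}^d$, and let $p=(\sin k^1,\dots,\sin k^d,u)$. This vector vanishes exactly at the $k_j$. The polynomial $D-u^2$ is even, so it vanishes to second order on $\{0,\pi\}^d$. The sines generate the ideal of this finite set. Hence $D=p^TA_0p$, where $A_0=A'\oplus1$ is a real symmetric matrix of trigonometric polynomials. By non-degeneracy, $A_0>0$ at each $k_j$.

The matrix $|p|^2-pp^T$ is nonnegative, and at every point $A_0$ is positive definite on its kernel. By compactness, $A=A_0+t(|p|^2-pp^T)$ is everywhere positive definite for $t$ large. We still have $D=p^TAp$.

Let $\tilde A$ have the Fourier coefficients $A_x/\prod_i(1-|x_i|/m)$. For $m$ large, $\tilde A\geq c$. For finitely supported $\sigma$,
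$$\langle\sigma,D\sigma\rangle=m^{-d}\sum_{B}\langle1_B\,p\sigma,\tilde A\,1_B\,p\sigma\rangle,$$
where $B$ runs over the cubes of $m^d$ sites and $p$ acts by convolution. Each term is a local quadratic form which dominates $c\sum_{x\in B}\sum_i|\sigma_{x+e_i}-\sigma_{x-e_i}|^2$. All the terms vanish exactly when $p\sigma=0$, that is, when $\sigma$ is a combination of the $\chi_j$. It remains to take $\{0,1\}^d$ as the unit cell and to apply Remark \ref{rem:block}.
\end{proof}

\subsection{Selection of collinear states}

Averaging $|z_x|^2=1$ over $x$ gives $\sum|v_j|^2=1$. Let $Z_j=\{\chi_jv:v\in\mathbb S^2\}$. These spheres are disjoint, and the point group permutes them transitively.

\begin{prop}
One has $Z_*=\bigcup_jZ_j$, and $\mu(z)-\mu_*\geq c\dist(z,Z_*)^2$ on $Z$.
\end{prop}
\begin{proof}
By \eqref{eq:rank}, we may compute $\mu$ on tori of large even side $n$. Since $Dz=0$, the quadratic part of the energy at $z$ is the restriction of $D$ to the tangent vectors, and its trace does not depend on $z$. Let $Y_j$ be the Hermitian operator $i\,v_j\times\cdot$ on $\C^3$, and let $Y=\sum_j\chi_j\otimes Y_j$. At the site $x$, $Y$ acts as $i\,z_x\times\cdot$, so $\|Y\|=1$. Formula \eqref{eq:mu} reads
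$$\mu(z)=c_1+c_2\lim n^{-d}\|X\|_1,\qquad X=\sqrt D\,Y\sqrt D,\quad c_2>0.$$
With $\|\cdot\|_2$ the Hilbert--Schmidt norm, we have
$$\|X\|_1-\tr(XY)\geq\tfrac12\tr\big(|X|(\operatorname{sgn}X-Y)^2\big)\geq\frac{\big\||X|-XY\big\|_2^2}{2\|X\|}\geq\frac{\|[X,Y]\|_2^2}{8\|X\|}.$$
In Fourier variables,
$$\tr(XY)=2\sum_j|v_j|^2\sum_k\sqrt{D(k)D(k+k_j)}.$$
By symmetry the inner sum does not depend on $j$. So $\tr(XY)$ does not depend on $z$, and it equals $\|X\|_1$ when $z\in\bigcup Z_j$.

The block of $[X,Y]$ from the momentum $k$ to the momentum $k+\lambda$ is
$$\big(\sqrt{D(k+\lambda)}-\sqrt{D(k)}\big)\sum_{k_i+k_j=\lambda}\sqrt{D(k+k_j)}\;Y_iY_j.$$
Let $\lambda\neq0$. The first factor is nonzero almost everywhere, because the support of $J$ generates $\Z^d$. In the sum, $j$ determines $i$, and the functions $\sqrt{D(\cdot+k_j)}$ which occur are linearly independent. Indeed, for $r\leq3$ there are just two of them; they are distinct, nonnegative, and have the same norm. For $r\geq4$, blowing up a linear relation at $k=0$ would give a relation between the square roots of the Hessians. These Hessians are pairwise non-proportional irreducible real polynomials, so their square roots are linearly independent.

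Since $\|Y_iY_j\|_2\geq|v_i||v_j|$, integration in $k$ gives
$$\lim n^{-d}\|[X,Y]\|_2^2\geq c\sum_{i\neq j}|v_i|^2|v_j|^2\geq c\big(1-\max_j|v_j|^2\big)\geq c\dist\Big(z,\bigcup Z_j\Big)^2.\qedhere$$
\end{proof}

The selection condition thus holds. The Toeplitz Hamiltonian is $(S+1)^{-2}$ times the Heisenberg Hamiltonian, up to a constant. Theorem A therefore covers the temperatures of Theorem B, once $s$ is increased. Its states have energy $O(1/N)$ per cell, so by stiffness neighbouring cells are close to the same point of $Z_j$. Finally, $\omega(\mathbf S_x\cdot\mathbf S_y)=(S+1)^2\,\E\,\sigma_x\cdot\sigma_y$ for $x\neq y$, and $z_x\cdot z_y=\chi_j(x-y)$ on $Z_j$. Averaging these states over the translations of the original lattice proves Theorem B. \qed

\begin{rem}
On the triangular lattice with $1/8<J_2/J_1<1$, the minima of $\hat J$ are the three nonzero points of order two \cite{JDGB,CJ}. In suitable coordinates, the Hessian at each of them is proportional to $(9J_2-J_1)s^2+(J_1-J_2)t^2$.

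On the face-centred cubic lattice, with $c_i=\cos(k^i/2)$ in cubic coordinates,
$$\hat J=4J_1(c_1c_2+c_2c_3+c_3c_1)+4J_2(c_1^2+c_2^2+c_3^2)+\text{const}.$$
For $J_2<0$, the minima are the three points where the $c_i$ are $\pm1$ and not all equal. For $J_2>J_1/2$, they are the four points where all $c_i$ vanish, and the four Hessians differ by the signs of their off-diagonal entries. All these minima are non-degenerate and of order two, so Theorem B applies.
\end{rem}

\begin{thebibliography}{99}\small
\bibitem{BM} E.~Bierstone, P.~Milman. Semianalytic and subanalytic sets. \emph{Publ. Math. IH\'ES} 67, 1988.
\bibitem{BCK} M.~Biskup, L.~Chayes, S.~Kivelson. Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry. \emph{Ann. Henri Poincar\'e} 5, 2004.
\bibitem{BCS} M.~Biskup, L.~Chayes, S.~Starr. Quantum spin systems at positive temperature. \emph{Comm. Math. Phys.} 269, 2007.
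\bibitem{BKU} C.~Borgs, R.~Koteck\'y, D.~Ueltschi. Low temperature phase diagrams for quantum perturbations of classical spin systems. \emph{Comm. Math. Phys.} 181, 1996.
\bibitem{BR} O.~Bratteli, D.~Robinson. \emph{Operator Algebras and Quantum Statistical Mechanics 2}. Springer, 1997.
\bibitem{CCL} P.~Chandra, P.~Coleman, A.~Larkin. Ising transition in frustrated Heisenberg models. \emph{Phys. Rev. Lett.} 64, 1990.
\bibitem{Cha} L.~Charles. Berezin--Toeplitz operators, a semi-classical approach. \emph{Comm. Math. Phys.} 239, 2003.
\bibitem{CJ} A.~Chubukov, T.~Jolicoeur. Order-from-disorder phenomena in Heisenberg antiferromagnets on a triangular lattice. \emph{Phys. Rev. B} 46, 1992.
\bibitem{DFF} N.~Datta, R.~Fern\'andez, J.~Fr\"ohlich. Low-temperature phase diagrams of quantum lattice systems I. \emph{J. Stat. Phys.} 84, 1996.
\bibitem{Del1} A.~Deleporte. Low-energy spectrum of Toeplitz operators: the case of wells. \emph{J. Spectr. Theory} 9, 2019.
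\bibitem{Del2} A.~Deleporte. Low-energy spectrum of Toeplitz operators with a miniwell. \emph{Comm. Math. Phys.} 378, 2020; arXiv:1610.05902.
\bibitem{DS} B.~Dou\c{c}ot, P.~Simon. A semiclassical analysis of order from disorder. \emph{J. Phys. A} 31, 1998.
\bibitem{FF} H.~Federer, W.~Fleming. Normal and integral currents. \emph{Ann. of Math.} 72, 1960.
\bibitem{FL} J.~Fr\"ohlich, E.~Lieb. Phase transitions in anisotropic lattice spin systems. \emph{Comm. Math. Phys.} 60, 1978.
\bibitem{HL} R.~Hardt, F.-H.~Lin. Mappings minimizing the $L^p$ norm of the gradient. \emph{Comm. Pure Appl. Math.} 40, 1987.
\bibitem{HS} B.~Helffer, J.~Sj\"ostrand. Multiple wells in the semi-classical limit I. \emph{Comm. Partial Differential Equations} 9, 1984.
\bibitem{Hen} C.~Henley. Ordering due to disorder in a frustrated vector antiferromagnet. \emph{Phys. Rev. Lett.} 62, 1989.
\bibitem{JDGB} T.~Jolicoeur, E.~Dagotto, E.~Gagliano, S.~Bacci. Ground-state properties of the $S=1/2$ Heisenberg antiferromagnet on a triangular lattice. \emph{Phys. Rev. B} 42, 1990.
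\bibitem{KU} R.~Koteck\'y, D.~Ueltschi. Effective interactions due to quantum fluctuations. \emph{Comm. Math. Phys.} 206, 1999.
\bibitem{LMP} J.~Lebowitz, A.~Mazel, E.~Presutti. Liquid-vapor phase transitions for systems with finite-range interactions. \emph{J. Stat. Phys.} 94, 1999.
\bibitem{Loj} S.~\L ojasiewicz. Sur les trajectoires du gradient d'une fonction analytique. \emph{Seminari di Geometria 1982--1983}, Bologna, 1984.
\bibitem{MM} L.~Modica, S.~Mortola. Un esempio di $\Gamma^-$-convergenza. \emph{Boll. Un. Mat. Ital. B} 14, 1977.
\bibitem{PS} S.~Pirogov, Ya.~Sinai. Phase diagrams of classical lattice systems. \emph{Theor. Math. Phys.} 25, 1975.
\bibitem{She} E.~Shender. Antiferromagnetic garnets with fluctuationally interacting sublattices. \emph{Sov. Phys. JETP} 56, 1982.
\bibitem{Vil} J.~Villain, R.~Bidaux, J.-P.~Carton, R.~Conte. Order as an effect of disorder. \emph{J. Physique} 41, 1980.
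\bibitem{Wil} J.~Williamson. On the algebraic problem concerning the normal forms of linear dynamical systems. \emph{Amer. J. Math.} 58, 1936.
\bibitem{YHS} T.~Yildirim, A.~Harris, E.~Shender. Frustration and quantum fluctuations in Heisenberg fcc antiferromagnets. \emph{Phys. Rev. B} 58, 1998.
\bibitem{YL} C.~Yin, A.~Lucas. Robust symmetry breaking in gapless quantum magnets. arXiv:2603.13212, 2026.
\end{thebibliography}
\end{document}
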